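\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\man}{\mathcal{X}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title{Halving H\"ormander's exponents for almost every elliptic pseudo-differential operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

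\begin{abstract}
Let $A$ be a positive elliptic pseudo-differential operator on a closed manifold of dimension $n\geq 2$. At frequency $\omega$, H\"ormander's local Weyl law bounds the eigenfunctions of $A$ by $\omega^{(n-1)/2}$, and its spectral function away from the diagonal by $\omega^{n-1}$. We prove that both bounds typically improve by a power, and that in large dimension both exponents are essentially divided by two. Conjugate $A$ by almost any small element of a fixed finite-dimensional family of unitary Fourier integral operators. Then the spectral function is $O(\omega^{(n-1)/2+\sqrt{3n/2}})$, uniformly away from the diagonal, and if the spectrum is simple every eigenfunction is $O(\omega^{(n+2)/4})$. A term of order $\sqrt n$ is necessary in the first exponent, and the second is within $3/4$ of the best possible. The operators are classical with $C^\infty$ symbols, and nothing is assumed about the Hamiltonian flow or the curvature of the level sets of the symbol. The off-diagonal errors in the weighted local Weyl laws improve accordingly.
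\end{abstract}

\tableofcontents

\section{Introduction}

This article asks how far the error term of the local Weyl law is from the truth for a typical elliptic operator. We give the answer here in its simplest form. The complete statements, which include weights, derivatives and $L^q$ norms, are in Section \ref{s.results}.

Let $\man$ be a smooth closed manifold of dimension $n\geq2$, with a smooth positive density $d\mu_\man$ and an auxiliary Riemannian distance. By an \textbf{elliptic operator} we mean a classical elliptic pseudo-differential operator $A$ of order $m>0$ which is self-adjoint and positive definite on $L^2(\man,d\mu_\man)$. Let $(e_j)_{j\geq1}$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_1\leq\lambda_2\leq\dots$, and set
\[
E_L(x,y)=\sum_{\lambda_j\leq L}e_j(x)\overline{e_j(y)},\qquad
K^s_L(x,y)=\sum_{\lambda_j\leq L}\lambda_j^{-s}e_j(x)\overline{e_j(y)}.
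\]
For $\eps>0$, let $\Omega_\eps=\{(x,y):\dist(x,y)>\eps\}$. H\"ormander's \textbf{local Weyl law} \cite{ho68} implies
\begin{equation}\label{e.hormander}
\|e_j\|_{L^\infty}=O\big(\lambda_j^{(n-1)/2m}\big),\qquad
\sup_{\Omega_\eps}|E_L|=O\big(L^{(n-1)/m}\big).
\end{equation}
Rivera \cite{riv} deduced from H\"ormander's law the asymptotics of the kernels $K^s_L$, which are the covariances of natural cut-off Gaussian fields. His error terms are limited by H\"ormander's.

Both estimates \eqref{e.hormander} are attained on the round sphere, but one expects much better for a typical operator. For Laplacians, Sogge and Zelditch \cite{sz02} replaced the first $O$ by $o$ for generic metrics, and B\'erard \cite{ber77} gained a logarithmic factor in non-positive curvature. Canzani and Galkowski \cite{cg22} gained a power of the logarithm in the integrated Weyl law for a predominant set of metrics of finite smoothness. Gains by a power are known in arithmetic or integrable situations, the best known example being \cite{is95}. Away from the diagonal, the average order of $E_L$ is $L^{(n-1)/2m}$ (see \cite{jp07,lps09}), and Dimakis \cite{dim26} recently obtained power improvements at typical points. Our first theorem comes close to this average order at all pairs of points and all energies simultaneously. Set
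\[
\gamma_n=\min\Big\{\frac{n-1}{2}+\sqrt{\frac{3n}{2}},\ \frac{29}{30}(n-1)\Big\},\qquad
\beta_n=\min\Big\{\frac{n+2}{4},\ \frac{9}{20}(n-1)\Big\}.
\]

\begin{theorem}\label{t.intro.1}
Fix $\eps>0$. There is a finite-dimensional family $(W_t)_{t\in\R^D}$ of unitary Fourier integral operators, with $W_0=\mathrm{Id}$, which has the following property. For every elliptic operator $A$ on $\man$ and Lebesgue almost every $t$ close enough to $0$, the spectral function of the elliptic operator $A_t=W_tAW_t^{-1}$ satisfies
\[
\sup_{\Omega_\eps}|E_L|=O\big(L^{\gamma_n/m}\big).
\]
\end{theorem}

The family is explicit and does not depend on $A$. This is what we mean by ``almost every elliptic operator''. As in the notion of predominance of \cite{cg22}, a probe passes through every operator, and the exceptional set has measure zero on each probe. Our second theorem concerns individual eigenfunctions.

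\begin{theorem}\label{t.intro.2}
With the same family, assume that $A$ has simple spectrum. For almost every $t$ close enough to $0$ there is $C<+\infty$ such that every solution of $A_te=\lambda e$ satisfies
\[
\|e\|_{L^\infty}\leq C\lambda^{\beta_n/m}\|e\|_{L^2}.
\]
In particular, the operators satisfying the conclusions of both theorems are dense among elliptic operators of order $m$.
\end{theorem}

Thus the exponents $\frac{n-1}2$ and $n-1$ become $\frac n4+O(1)$ and $\frac n2+O(\sqrt n)$. These two expressions cannot be improved.

\begin{theorem}\label{t.sharp}
\begin{enumerate}
\item Let $h$ be the largest integer such that $h(h+3)\leq 2(n-1)$, so that $h>\sqrt{2n}-\frac52$. On every $\man$ there are $\eps>0$ and a non-empty $C^\infty$-open set of principal symbols such that, for every elliptic operator with such a symbol, a bound $\sup_{\Omega_\eps}|E_L|=O(L^{\gamma/m})$ requires
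\[
\gamma\geq\frac{n-1}{2}+\frac h6.
\]
\item On the sphere $S^n$ there is an elliptic operator $A$ with simple spectrum such that, for every small $t$, infinitely many normalized eigenfunctions of $A_t$ satisfy $\|e\|_{L^\infty}\geq c\lambda^{(n-1)/4m}$, with $c>0$.
\end{enumerate}
\end{theorem}

The idea of averaging an eigenfunction over a finite-dimensional family of unitary propagators appears in the work of Eswarathasan and Toth \cite{et13} and of Canzani, Jakobson and Toth \cite{cjt14}. These authors estimate averages of its value at a point, which does not control the supremum. The result closest to ours is due to Ingremeau and Vogel \cite{iv24}. On a negatively curved manifold, they conjugate the Laplacian by a random propagator and gain a power in the first estimate of \eqref{e.hormander}. Their perturbation changes with the frequency and oscillates at a scale that shrinks with it. Their gain in the exponent is larger than ours for $n=2,3$, but it stays below $1/2$ in every dimension. Here a single smooth operator serves for all frequencies, there is no geometric assumption, and the gain is at least $(n-4)/4$. We know of no earlier counterpart of Theorem \ref{t.intro.1}.

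Our results have two limitations. First, they hold in H\"ormander's class of pseudo-differential operators. If $A$ is a Laplacian, $A_t$ is in general not a differential operator, and we prove nothing about generic Riemannian metrics. Second, conjugation preserves the spectrum, so it cannot improve the remainder in the counting function. For this reason we do not improve the remainder of $E_L$ on the diagonal.

\subsection{An example: operators close to the Laplacian}

Let $\Delta\geq0$ be the Laplacian of a Riemannian metric on $\man$, let $d\mu_\man$ be the volume density, and take $A=\Delta+1$. At the critical weight $s=n/2$ of \cite{riv}, the kernel $K^{n/2}_L$ is the covariance of a cut-off log-correlated Gaussian field. Estimate \eqref{e.hormander} shows that it converges on $\Omega_\eps$ at the rate $L^{-1/2}$, whatever the dimension. Theorem \ref{t.main.2} below, with $m=2$, gives a rate that improves with $n$.

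\begin{corollary}
Fix $\eps>0$. There are elliptic operators $A'$ arbitrarily close to $\Delta+1$, and with the same spectrum, for which, uniformly on $\Omega_\eps$,
\[
K^{n/2}_L(x,y)=(A')^{-n/2}(x,y)+O\Big(L^{-\frac{n+1}{4}+\sqrt{3n/8}}\Big).
\]
\end{corollary}

\section{Statement of the main results}\label{s.results}

We fix notation in Subsection \ref{ss.setting} and construct the family $(W_t)$ in Subsection \ref{ss.ample}. In Subsection \ref{ss.main} we state the general theorems and deduce Theorems \ref{t.intro.1} and \ref{t.intro.2}.

\subsection{General setting}\label{ss.setting}

Throughout, $d=n-1$ and $\eps>0$ is fixed. By \cite{see67}, $P=A^{1/m}$ is a classical elliptic operator of order one. We write $p>0$ for its principal symbol and $\omega_j=\lambda_j^{1/m}$ for its eigenvalues. The kernel $A^{-s}(x,y)$ of the pseudo-differential operator $A^{-s}$ is smooth off the diagonal.

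For each integer $\omega\geq1$, let $\calH_\omega$ be the span of the $e_j$ with $\omega-1<\omega_j\leq\omega$, and let $\Pi_\omega$ be the orthogonal projector on $\calH_\omega$. Weyl's law implies that, for every $\delta>0$,
\begin{equation}\label{e.weyl}
\sum_j\omega_j^{-n-\delta}<+\infty,\qquad
\sum_{\omega\geq1}(1+\dim\calH_\omega)\,\omega^{-n-\delta}<+\infty.
\end{equation}

\subsection{Ample families}\label{ss.ample}

Set $r=\max(2n+1,115)$ and $\eps'=\eps/12$.

\begin{definition}\label{d.ample}
Let $B_1,\dots,B_D$ be symmetric classical pseudo-differential operators of order one, with principal symbols $b_1,\dots,b_D$. They form an \textbf{ample family} if the following two conditions hold.
\begin{enumerate}
\item The kernel of each $B_\ell$ is supported in $U_\ell\times U_\ell$, where $U_\ell$ has diameter at most $\eps'$.
\item For each $x\in\man$ and $\xi\in T^*_x\man\setminus\{0\}$, the $r$-jets at $\xi$ of the functions $b_\ell(x,\cdot)$ span the space of $r$-jets at $\xi$ of real $1$-homogeneous functions on $T_x^*\man$.
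\end{enumerate}
\end{definition}

Ample families exist. Cover $\man$ by finitely many charts of diameter at most $\eps'$ in which $d\mu_\man$ is the Lebesgue measure. Choose real cut-off functions $\chi$, supported in these charts, with no common zero. Take all the operators $\chi\, b_\alpha(-i\partial)\,\chi$ with $|\alpha|\leq r$, where $b_\alpha$ is smooth, real and equal to $\xi^\alpha|\xi|^{1-|\alpha|}$ for $|\xi|\geq1$. The second condition holds because polynomials of degree at most $r$ realize every $r$-jet on the unit sphere.

Given an ample family, set
\[
W_t=\exp\Big(i\sum_{\ell=1}^Dt_\ell B_\ell\Big),\qquad A_t=W_tAW_t^{-1}.
\]
We use the following standard facts on first order hyperbolic equations (see \cite[\S23.1 and \S25.3]{ho85}). The operator $W_t$ is a unitary Fourier integral operator, and it is bounded on every Sobolev space, uniformly for bounded $t$. By Egorov's theorem, $A_t$ is an elliptic operator of order $m$ which depends continuously on $t$ in the usual Fr\'echet topology. Its eigenvalues are the $\lambda_j$, with eigenfunctions $W_te_j$.

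\subsection{Estimates for almost every operator}\label{ss.main}

Fix an ample family, an elliptic operator $A$ and an orthonormal eigenbasis $(e_j)$ of $A$. There is $t_0>0$ such that the two theorems below hold with $\calT=[-t_0,t_0]^D$.

\begin{theorem}\label{t.main.1}
For almost every $t\in\calT$ the following holds.
\begin{enumerate}
\item We have $\|W_te_j\|_{L^\infty}=O(\omega_j^{\beta_n})$ as $j\to+\infty$.
\item There is a set of indices $j$ of density one along which, for each $\delta>0$ and each $2\leq q\leq 2(n+1)$,
\[
\|W_te_j\|_{L^q}=O\Big(\omega_j^{\frac{n-1}{2}\left(\frac12-\frac1q\right)+\delta}\Big),\qquad
\|W_te_j\|_{L^\infty}=O\big(\omega_j^{n/4+\delta}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent $\frac{n-1}2(\frac12-\frac1q)$ is that of a Gaussian beam. For a general Laplacian it is valid only up to $q=2(n+1)/(n-1)$, see \cite{sog88}, and the proof of that estimate uses the curvature of the level sets of the symbol.
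\end{remark}

We write $E_{L,t}$ and $K^s_{L,t}$ for the kernels associated with $A_t$.

\begin{theorem}\label{t.main.2}
For almost every $t\in\calT$, for every $s\in\R$ and every $l\in\N$, as $L\to+\infty$,
\[
\big\|K^s_{L,t}-A_t^{-s}(\cdot,\cdot)\big\|_{C^l(\Omega_\eps)}=O\big(L^{-s+(\gamma_n+l)/m}\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t.intro.1} and \ref{t.intro.2}]
Theorem \ref{t.intro.1} is the case $s=l=0$ of Theorem \ref{t.main.2}, since the kernel of the identity vanishes on $\Omega_\eps$. If the spectrum is simple, every eigenfunction of $A_t$ is a multiple of some $W_te_j$, and Theorem \ref{t.main.1} gives the bound of Theorem \ref{t.intro.2}.

For the density statement, note that the spectrum of any elliptic operator can be made simple by adding an arbitrarily small smoothing operator $\sum_jc_j\langle\cdot,e_j\rangle e_j$, with $c_j\geq0$ rapidly decreasing. One then lets $t$ tend to $0$ outside the exceptional sets.
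\end{proof}

\section{Heuristics and proof outline}

We first describe a model computation. We then state the two moment estimates from which the main theorems follow.

\subsection{Heuristics}

Locally, an eigenfunction of frequency $\omega$ is a superposition of waves indexed by a direction $\theta\in\R^d$, with an $L^2$ density $f$. The operator $W_t$ shifts the phase of each wave. For an ample family, a model for the value at a point is
\[
F(t)=\omega^{d/2}\int_{|\theta|\leq1}\exp\Big(i\omega\sum_{|\alpha|\leq r}t_\alpha\theta^\alpha\Big)f(\theta)\,d\theta,\qquad\|f\|_{L^2}=1.
\]
H\"ormander's bound corresponds to the Cauchy--Schwarz inequality $|F|\lesssim\omega^{d/2}$.

Now average $|F|^{2k}$ in $t$. Two $k$-tuples of directions interfere only if their power sums agree up to $O(1/\omega)$. The sums of degrees one and two give $d(d+3)/2$ conditions, which are uniformly independent once $k=d+2$. Hence the $L^{2(n+1)}$ norm of $F$ is smaller than $\omega^{d/4}$. A union bound over $\omega^n$ points and $\omega^n$ eigenfunctions multiplies this by $\omega^{2n/(2n+2)}$, which is less than $\omega$. This gives the exponent $n/4+O(1)$.

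Off the diagonal, $E_L$ is essentially the kernel of an operator $Z$ acting on a few of the spaces $\calH_\omega$. This operator depends on the dynamics for all times, and we use only that its norm is bounded. The parameters acting near $x$ and near $y$ are independent. As a result, the moments of the kernel of $Z$ are at most those obtained when $Z$ is the identity. These are the moments of a generic diffraction integral, which are governed by caustics, as in Berry's theory of twinkling \cite{berry77}. The caustics produce the term $\sqrt n$.

\subsection{Proof strategy}

There is $t_0>0$ for which the following two propositions hold.

\begin{proposition}\label{p.one}
Let $(q,\kappa)$ be one of the pairs
\[
\Big(2n+2,\ \frac{n(n-1)}{4(n+1)}\Big),\qquad\Big(116,\ \frac d2-\frac{10d}{116}\Big).
\]
Then, uniformly for $\omega\geq1$, $v\in\calH_\omega$ and $x\in\man$,
\[
\Big(\int_\calT|W_tv(x)|^q\,dt\Big)^{1/q}\leq C\omega^{\kappa}\|v\|_{L^2}.
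\]
\end{proposition}

For a linear operator $Z$ on $\calH_\omega$, let $Z_t(x,y)$ be the kernel of $W_tZ\Pi_\omega W_t^{-1}$.

\begin{proposition}\label{p.two}
Let $(q,\kappa)$ be one of the pairs
\[
\Big(2k,\ \frac d2+\frac{(k-1)(k-2)}{4k}\Big),\qquad\Big(116,\ d-\frac{10d}{116}\Big),
\]
where $k$ is an integer with $2\leq k\leq(r+1)/2$. Then, uniformly for $\omega\geq1$, $Z$ and $(x,y)\in\Omega_{\eps/2}$,
\[
\Big(\int_\calT|Z_t(x,y)|^q\,dt\Big)^{1/q}\leq C\omega^{\kappa}\ln(2\omega)\,\|Z\|,
\]
where $\|Z\|$ is the operator norm.
\end{proposition}

Lemma \ref{l.waves} reduces both statements to oscillatory integrals like $F$. The true phase is not linear in $t$, and its nonlinear part must be controlled even when the $2k$ directions nearly coincide. We do this with Kergin interpolation (Lemma \ref{l.kergin}), which Gass and Stecconi \cite{gs24} used against a similar degeneracy in the Kac--Rice formula. The remaining volume computations are in Lemma \ref{l.volume}. The dependencies are as follows.
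\[
\text{Lemmas \ref{l.kergin}, \ref{l.waves}, \ref{l.volume}}\ \longrightarrow\ \text{Lemma \ref{l.moment}}\ \longrightarrow\
\begin{cases}
\text{Proposition \ref{p.one}}\ \longrightarrow\ \text{Theorem \ref{t.main.1}},\\
\text{Proposition \ref{p.two}}\ \longrightarrow\ \text{Theorem \ref{t.main.2}}.
\end{cases}
\]
Theorem \ref{t.sharp} is proved independently in Section \ref{s.sharp}.

\section{Preliminary results}

This section contains the interpolation inequality, the decomposition of $W_tv$ into waves and the volume estimates. We write $\ball_c$ for the closed ball of radius $c$ centered at $0$ in $\R^d$.

\subsection{Power sums and interpolation}

Let $k\geq1$ satisfy $2k-1\leq r$. Given $\boldsymbol\theta=(\theta_1,\dots,\theta_k)$ and $\boldsymbol\theta'=(\theta'_1,\dots,\theta'_k)$ in $\ball_1^k$, set
\[
\nu(u)=\sum_{a=1}^k\big(u(\theta_a)-u(\theta'_a)\big),\qquad|\nu|=\max_{|\alpha|\leq r}|\nu(\theta^\alpha)|.
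\]

\begin{lemma}\label{l.kergin}
There is $C_0=C_0(r,d)$ such that, for all $0<c\leq1$, all $\boldsymbol\theta,\boldsymbol\theta'\in\ball_c^k$ and all $u\in C^\infty(\ball_c)$,
\[
|\nu(u)|\leq C_0\|u\|_{C^r(\ball_c)}\,|\nu|.
\]
\end{lemma}

\begin{proof}
Call the $2k$ points $z_0,\dots,z_{2k-1}$. Their Kergin polynomial \cite{ker80,mm80} is
\[
\mathcal Ku(z)=\sum_{a=0}^{2k-1}\int_{\Sigma_a}D^au(\sigma_0z_0+\dots+\sigma_az_a)(z-z_0,\dots,z-z_{a-1})\,d\sigma_1\cdots d\sigma_a,
\]
where $\Sigma_a=\{\sigma\in\R_+^{a+1}:\sigma_0+\dots+\sigma_a=1\}$. It agrees with $u$ at every $z_a$, so $\nu(u)=\nu(\mathcal Ku)$. The formula shows that $\mathcal Ku$ has degree at most $r$, and that the absolute values of its coefficients sum to at most $C_0\|u\|_{C^r(\ball_c)}$.
\end{proof}

\subsection{Decomposition into waves}

For $x_0\in\man$, let $I(x_0)$ be the set of indices $\ell$ such that $U_\ell$ meets the ball $B(x_0,\eps')$. We write $t'=(t_\ell)_{\ell\in I(x_0)}$ and use the supremum norm on parameters. The next lemma follows from geometric optics and is proved in Appendix \ref{s.appendix}.

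\begin{lemma}\label{l.waves}
Let $x_0\in\man$. There are a compact neighborhood $U\subset B(x_0,\eps')$ of $x_0$, a number $t_0>0$ and finitely many quadruples $(c,\Phi,(a_\rho)_{\rho\geq1},(S_\rho)_{\rho\geq1})$ with the following properties.
\begin{enumerate}
\item We have $0<c\leq1$. The real function $\Phi(t',x,\theta)$ and the functions $a_\rho(t',x,\theta)$ are smooth on $\{|t'|\leq2t_0\}\times U\times\ball_c$. The function $a_\rho$ and each of its $t'$-derivatives are bounded uniformly in $\rho$.
\item For each $|\alpha|\leq r$ there is a constant vector $w_\alpha$ such that, for $|t'|\leq 2t_0$ and $x\in U$,
\[
\big\|w_\alpha\cdot\partial_{t'}\Phi(t',x,\cdot)-\theta^\alpha\big\|_{C^r(\ball_c)}\leq\frac1{2C_0}.
\]
\item The operators $S_\rho:L^2(\man)\to L^2(\ball_c)$ do not depend on $(t,x)$, and for every $N$,
\[
\|S_\rho\Pi_\omega\|\leq C_N(1+|\rho-\omega|)^{-N}.
\]
\item Let $g_\rho(t',x)\in L^2(\ball_c)$ be the function $\theta\mapsto\rho^{d/2}e^{-i\rho\Phi(t',x,\theta)}\,\overline{a_\rho(t',x,\theta)}$. For every $N$, uniformly for $|t|\leq t_0$, $x\in U$ and $v\in\calH_\omega$,
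\begin{equation}\label{e.waves}
W_tv(x)=\sum\int_1^{+\infty}\langle S_\rho v,g_\rho(t',x)\rangle\,d\rho+O\big(\omega^{-N}\|v\|_{L^2}\big),
\end{equation}
where the sum runs over the quadruples.
\end{enumerate}
\end{lemma}

We cover $\man$ by finitely many of these sets $U$, and we define $\calT$ using the smallest of the corresponding numbers $t_0$.

\subsection{Volume estimates}

For $\rho\geq1$, and $N$ large enough in terms of $k$ and $d$, set
\[
V_k(\rho)=\sup_{\boldsymbol\theta\in\ball_1^k}\int_{\ball_1^k}(1+\rho|\nu|)^{-N}d\boldsymbol\theta',\qquad
J_k(\rho)=\iint_{\ball_1^k\times\ball_1^k}(1+\rho|\nu|)^{-N}d\boldsymbol\theta\,d\boldsymbol\theta'.
\]
Note that $J_k\leq CV_k$. The first estimate below is closely related to the restriction theorem for the quadratic surface of \cite{ob05}.

\begin{lemma}\label{l.volume}
We have:
\begin{enumerate}
\item $V_{d+2}(\rho)\leq C\rho^{-d(d+3)/2}$;
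\item $V_{58}(\rho)\leq C\rho^{-10d}$;
\item $J_k(\rho)\leq C\rho^{-kd+(k-1)(k-2)/2}\ln(2\rho)$ for $k\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $e$ of the power sums $\sum_a\theta_a^\alpha$ map the Lebesgue measure of $\ball_1^k$ to a measure with bounded density on $\R^e$. Then $V_k(\rho)\leq C\rho^{-e}$. We use this observation for the first two points.

We also use an orthogonal change of variables $\boldsymbol\theta\mapsto(X_0,X)$, acting on the index $a$, where $X_0\in\R^d$ and $X$ is a $d\times(k-1)$ matrix. It is chosen so that
\[
\sum_a\theta_a=\sqrt k\,X_0,\qquad\sum_a\theta_a\theta_a^T=X_0X_0^T+XX^T.
\]

1. For $k-1\geq d$, Wishart's formula \cite[Theorem 2.1.14]{mui82} says that $X\mapsto XX^T$ maps the Lebesgue measure to a constant multiple of $\det(Y)^{(k-d-2)/2}dY$ on positive definite matrices. For $k=d+2$ this density is constant. The $d+d(d+1)/2$ power sums of degrees one and two therefore have a bounded joint density.

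2. By the theorem of Arkhipov, Chubarikov and Karatsuba on Tarry's integral \cite[Theorem 1.3]{ack04}, the function
\[
I(y)=\int_0^1e^{i(y_1u+\dots+y_eu^e)}du,\qquad y\in\R^e,
\]
belongs to $L^{k}(\R^e)$ for every even $k>e(e+1)/2+1$. An affine change of variable allows us to replace $[0,1]$ by $[-1,1]$. Take $e=10$ and $k=58$. The image of the Lebesgue measure of $[-1,1]^{58}$ under the first ten power sums has Fourier transform $I^{58}\in L^1$, so it has a bounded density. Applying this to each of the $d$ coordinates gives $10d$ power sums with bounded joint density.

3. All the variables are bounded, so $|X_0-X_0'|+|XX^T-X'X'^T|\leq C|\nu|$. Integrating in $X_0$ and $X_0'$ and decomposing dyadically, we get
\begin{equation}\label{e.dyadic}
J_k(\rho)\leq C\rho^{-d}\sum_{b\geq0}2^{-bN/2}\,\mathcal V(2^b/\rho),
\end{equation}
where $\mathcal V(\delta)$ is the volume of the set $\{|X|,|X'|\leq C,\ |XX^T-X'X'^T|\leq\delta\}$.

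Choose a Schwartz function $\varphi\geq0$ on symmetric matrices which is at least $1$ on the unit ball and has compactly supported Fourier transform. For $\delta\leq1$, Fourier inversion and Gaussian integration give
\[
\mathcal V(\delta)\leq C\iint e^{-|X|^2-|X'|^2}\varphi\Big(\frac{XX^T-X'X'^T}{\delta}\Big)dX\,dX'
\leq C\delta^{\frac{d(d+1)}2}\int_{|Y|\leq C/\delta}\frac{dY}{|\det(\mathrm{Id}-iY)|^{k-1}}.
\]
Order the eigenvalues of the symmetric matrix $Y$ so that $|y_1|\leq\dots\leq|y_d|$. Their Jacobian is $\prod_{a<b}|y_a-y_b|\leq C\prod_a|y_a|^{a-1}$. The last integral is thus at most
\[
C\prod_{a=1}^d\int_0^{C/\delta}(1+y)^{a-k}dy\leq C\delta^{-\sum_a(a-k+1)_+}\ln(2+1/\delta).
\]
Hence $\mathcal V(\delta)\leq C\delta^{e}\ln(2+1/\delta)$, where
\[
e=\sum_{a=1}^d\min(a,k-1)\geq(k-1)d-\frac{(k-1)(k-2)}2.
\]
This bound on $\mathcal V$ is trivially true for $\delta\geq1$ as well. Inserting it in \eqref{e.dyadic} proves the third point.
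\end{proof}

\section{Proof of Propositions \ref{p.one} and \ref{p.two}}

Fix one of the quadruples of Lemma \ref{l.waves} and an integer $k$ with $2k-1\leq r$. Let $\chi(t')\geq0$ be smooth, equal to $1$ for $|t'|\leq t_0$ and supported in $|t'|<2t_0$. For $x\in U$, define a non-negative operator on $L^2(\ball_c^k)$ by
\[
M_\rho(x)f=\int\chi(t')\,\big\langle f,g_\rho(t',x)^{\otimes k}\big\rangle\,g_\rho(t',x)^{\otimes k}\,dt'.
\]
Its operator norm governs Proposition \ref{p.one}, and its Hilbert--Schmidt norm governs Proposition \ref{p.two}.

\begin{lemma}\label{l.moment}
Uniformly for $x\in U$ and $\rho\geq1$,
\[
\|M_\rho(x)\|\leq C\rho^{kd}V_k(\rho),\qquad\|M_\rho(x)\|_{\HS}^2\leq C\rho^{2kd}J_k(\rho).
\]
\end{lemma}

\begin{proof}
The kernel of $M_\rho(x)$ at $(\boldsymbol\theta,\boldsymbol\theta')$ is
\[
\rho^{kd}\int e^{-i\rho\Psi(t')}\chi(t')\prod_{b=1}^k\overline{a_\rho(t',x,\theta_b)}\,a_\rho(t',x,\theta'_b)\,dt',\qquad\Psi(t')=\nu\big(\Phi(t',x,\cdot)\big).
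\]
By Lemma \ref{l.kergin}, every derivative of $\Psi$ is $O(|\nu|)$. By the same lemma and the second point of Lemma \ref{l.waves},
\[
|\nu(\theta^\alpha)-w_\alpha\cdot\partial_{t'}\Psi|\leq\tfrac12|\nu|\qquad\text{for all }|\alpha|\leq r.
\]
Choosing $\alpha$ with $|\nu(\theta^\alpha)|=|\nu|$ gives $|\partial_{t'}\Psi|\geq|\nu|/C$.

So, when $|\nu|\neq0$, the phase $\Psi/|\nu|$ is bounded in $C^\infty$ and its gradient is bounded from below. The amplitude is bounded in $C_c^\infty$. Repeated integration by parts shows that the kernel is $O(\rho^{kd}(1+\rho|\nu|)^{-N})$ for every $N$, and this is obvious when $|\nu|=0$. Since $|\nu|$ is symmetric in $(\boldsymbol\theta,\boldsymbol\theta')$, Schur's test gives the first estimate. Integrating the square of the kernel gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.one}]
Let $k=q/2$, so that $k=d+2$ or $k=58$. In both cases Lemma \ref{l.volume} gives $\rho^{kd}V_k(\rho)\leq C\rho^{q\kappa}$. For every $f\in L^2(\ball_c)$ we therefore have
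\[
\int_\calT|\langle f,g_\rho(t',x)\rangle|^{q}dt\leq C\big\langle M_\rho(x)f^{\otimes k},f^{\otimes k}\big\rangle\leq C\rho^{q\kappa}\|f\|^{q}.
\]
Apply this to $f=S_\rho v$ and use Minkowski's inequality in \eqref{e.waves}. By the third point of Lemma \ref{l.waves}, the $L^q(\calT)$ norm of $W_tv(x)$ is at most
\[
C\|v\|_{L^2}\Big(\omega^{-N}+\int_1^{+\infty}\rho^\kappa(1+|\rho-\omega|)^{-N}d\rho\Big)\leq C\omega^\kappa\|v\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.two}]
Let $\Xi(t,x)\in\calH_\omega$ be defined by $W_tv(x)=\langle v,\Xi(t,x)\rangle$ for all $v\in\calH_\omega$. Then
\[
Z_t(x,y)=\langle Z\,\Xi(t,y),\Xi(t,x)\rangle.
\]
Let $x$ and $y$ belong to the sets of our covering centered at $x_0$ and $y_0$. Equation \eqref{e.waves} says that, in the $L^2$ norm,
\[
\Xi(t,x)=\sum\int_1^{+\infty}\Pi_\omega S_\rho^*\,g_\rho(t',x)\,d\rho+O(\omega^{-N}).
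\]
In particular $\|\Xi(t,x)\|=O(\omega^{d/2})$. We mark the corresponding objects at $y_0$ with a tilde and write $t''=(t_\ell)_{\ell\in I(y_0)}$. With $Z_{\rho,\tilde\rho}=S_\rho Z\Pi_\omega\tilde S_{\tilde\rho}^*$, we obtain
\begin{equation}\label{e.kernel}
Z_t(x,y)=\sum\iint\big\langle Z_{\rho,\tilde\rho}\,\tilde g_{\tilde\rho}(t'',y),\,g_\rho(t',x)\big\rangle\,d\rho\,d\tilde\rho+O(\|Z\|),
\end{equation}
where the sum is finite and
\begin{equation}\label{e.Z}
\|Z_{\rho,\tilde\rho}\|\leq C_N\|Z\|(1+|\rho-\omega|)^{-N}(1+|\tilde\rho-\omega|)^{-N}.
\end{equation}

Since $\dist(x,y)>6\eps'$, we have $\dist(x_0,y_0)>4\eps'$. No $U_\ell$ can then meet both $B(x_0,\eps')$ and $B(y_0,\eps')$. Hence $t'$ and $t''$ are disjoint groups of variables, and we can integrate in them separately. With $k=q/2$ this gives
\begin{align*}
\int_\calT\big|\big\langle Z_{\rho,\tilde\rho}\,\tilde g_{\tilde\rho}(t'',y),g_\rho(t',x)\big\rangle\big|^{2k}dt
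&\leq C\operatorname{tr}\Big(M_\rho(x)\,Z_{\rho,\tilde\rho}^{\otimes k}\,\tilde M_{\tilde\rho}(y)\,(Z_{\rho,\tilde\rho}^*)^{\otimes k}\Big)\\
&\leq C\|Z_{\rho,\tilde\rho}\|^{2k}\,\|M_\rho(x)\|_{\HS}\,\|\tilde M_{\tilde\rho}(y)\|_{\HS}.
\end{align*}
By Lemma \ref{l.moment} and the third or second point of Lemma \ref{l.volume}, according to the pair $(q,\kappa)$, we have $\|M_\rho(x)\|_{\HS}\leq C(\rho^\kappa\ln(2\rho))^{k}$. The same holds for $\tilde M_{\tilde\rho}(y)$. The $L^q(\calT)$ norm of the integrand in \eqref{e.kernel} is therefore at most
\[
C\|Z_{\rho,\tilde\rho}\|\,\big(\rho^\kappa\ln(2\rho)\big)^{1/2}\big(\tilde\rho^\kappa\ln(2\tilde\rho)\big)^{1/2}.
\]
Minkowski's inequality and \eqref{e.Z} complete the proof.
\end{proof}

\section{Proof of Theorems \ref{t.main.1} and \ref{t.main.2}}

We pass from $L^q$ norms to uniform norms by an elementary inequality. Let $Y$ and $Y'$ be open subsets of a closed manifold of dimension $e$, with $\overline Y\subset Y'$. For $l<N$, $R\geq1$ and $u$ smooth,
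\begin{equation}\label{e.bernstein}
\|u\|_{C^l(Y)}\leq C\Big(R^{l+e/q}\|u\|_{L^q(Y')}+R^{l-N}\|u\|_{C^N(Y')}\Big).
\end{equation}
To see this, compare $u$ with its Taylor polynomial of degree $N-1$ on a ball of radius $c/R$, rescale, and use the equivalence of norms on polynomials. We also note that, by the Sobolev embedding theorem and the boundedness of $W_t$ on Sobolev spaces,
\begin{equation}\label{e.crude}
\|W_te_j\|_{C^N}\leq C_N(1+\omega_j)^{N+n},\qquad t\in\calT.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.main.1}]
Let $(q,\kappa)$ be as in Proposition \ref{p.one} and let $\delta>0$. Integrating that proposition over $x$ gives
\begin{equation}\label{e.mean}
\int_\calT\|W_te_j\|_{L^q}^q\,dt\leq C\omega_j^{q\kappa}.
\end{equation}
By \eqref{e.weyl}, the series $\sum_j\omega_j^{-q\kappa-n-\delta}\|W_te_j\|_{L^q}^q$ is integrable over $\calT$, so it converges for almost every $t$. For such $t$ we have $\|W_te_j\|_{L^q}=O(\omega_j^{\kappa+(n+\delta)/q})$.

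Apply \eqref{e.bernstein} on $\man$ with $l=0$, $R=(1+\omega_j)^{1+\delta}$ and $N\geq n/\delta$. By \eqref{e.crude} its second term is bounded, and
\begin{equation}\label{e.sup}
\|W_te_j\|_{L^\infty}\leq C\omega_j^{(1+\delta)n/q}\|W_te_j\|_{L^q}+C.
\end{equation}
Since $\delta$ is arbitrary, $\|W_te_j\|_{L^\infty}=O(\omega_j^\beta)$ for almost every $t$ whenever $\beta>\kappa+2n/q$. For the two pairs, using $n\leq2d$, the number $\kappa+2n/q$ equals
\[
\frac{n(n+3)}{4(n+1)}<\frac{n+2}4\qquad\text{and}\qquad\frac d2-\frac{10d-2n}{116}\leq\frac d2-\frac{6d}{116}<\frac{9d}{20}.
\]
This proves the first point.

For the second point take $q=2n+2$, so that $\kappa=\frac d2(\frac12-\frac1q)$. By \eqref{e.mean}, for almost every $t$,
\[
\sum_j\frac{\omega_j^{-q\kappa}\|W_te_j\|_{L^q}^q}{j\ln^2(j+1)}<+\infty.
\]
The indices with $\|W_te_j\|_{L^q}^q>\omega_j^{q\kappa}\ln^2(j+1)$ thus satisfy $\sum1/j<+\infty$, so they have density zero. For the other indices we get the stated $L^{2n+2}$ bound, since $j=O(\omega_j^n)$. Interpolation with $L^2$ gives the smaller exponents. Finally \eqref{e.sup} gives the $L^\infty$ bound, because $\kappa+n/q=n/4$.
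\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main.2}]
We treat $E_{L,t}$ first, by splitting it into a short time part and a remainder.

\emph{The short time part.} Let $P_t=W_tPW_t^{-1}$. Its Hamiltonian flow has bounded speed, uniformly for $t\in\calT$. By propagation of singularities there is $\tau_0>0$ such that, for every $t\in\calT$, the kernel $e^{i\tau P_t}(x,y)$ is smooth in $(\tau,x,y)$ for $|\tau|<\tau_0$ and $(x,y)\in\Omega_{\eps/2}$.

Let $\varrho$ be a Schwartz function of integral one whose Fourier transform is supported in $(-\tau_0,\tau_0)$, and let $H(\sigma)=\int_\sigma^{+\infty}\varrho$. The kernel of
\[
\varrho(P_t-\sigma)=\frac1{2\pi}\int\hat\varrho(\tau)e^{-i\tau\sigma}e^{i\tau P_t}d\tau
\]
decreases rapidly in $C^l(\Omega_\eps)$ as $|\sigma|\to+\infty$. Hence the kernel of $H(P_t-\omega)=\int_{-\infty}^\omega\varrho(P_t-\sigma)\,d\sigma$ is bounded in $C^l(\Omega_\eps)$, uniformly in $\omega$.

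\emph{The remainder.} Given $L>0$, let $\omega=\lceil L^{1/m}\rceil$ and
\[
f_L(\sigma)=\mathbf 1[\sigma\leq L^{1/m}]-H(\sigma-\omega).
\]
Then $|f_L(\sigma)|\leq C_N(1+|\sigma-\omega|)^{-N}$ for every $N$. Let $G_{L,t}$ be the kernel of $f_L(P_t)$. It is the difference between $E_{L,t}$ and the short time part.

Apply Proposition \ref{p.two} to the restriction of $f_L(P)$ to each $\calH_{\omega'}$, sum over $\omega'$, and integrate in $(x,y)$. This gives
\[
\int_\calT\|G_{L,t}\|^q_{L^q(\Omega_{\eps/2})}\,dt\leq C\big(\omega^\kappa\ln(2\omega)\big)^q.
\]
For a given $\omega$, the operator $f_L(P)$ takes at most $1+\dim\calH_\omega$ values as $L$ varies. Multiply the last inequality by $\omega^{-q\kappa-n-q\delta}$, and sum over these values and over $\omega$. The sum converges by \eqref{e.weyl}. Letting $\delta$ run through a sequence tending to $0$, we find a set of full measure in $\calT$ on which
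\[
\|G_{L,t}\|_{L^q(\Omega_{\eps/2})}=O\big(\omega^{\kappa+n/q+\delta}\big)\qquad\text{for every }\delta>0.
\]
Fix $t$ in this set. By \eqref{e.crude} and Weyl's law, $\|G_{L,t}\|_{C^N}=O(\omega^{N+3n})$. Apply \eqref{e.bernstein} on $\man\times\man$, with $R=\omega^{1+\delta}$, $\delta$ small and $N$ large. Adding the short time part, we obtain for every $l\in\N$
\begin{equation}\label{e.E}
\|E_{L,t}\|_{C^l(\Omega_\eps)}=O\big(L^{(\gamma+l)/m}\big)\qquad\text{for every }\gamma>\kappa+\frac{3n}q.
\end{equation}

\emph{The exponent.} Take $k=\lceil\sqrt{6n+2}\,\rceil$, which satisfies $2\leq k\leq\max(n+1,58)=(r+1)/2$. For the first pair of Proposition \ref{p.two},
\[
\kappa+\frac{3n}{q}=\frac d2+\frac{k-3}4+\frac{3n+1}{2k}\leq\frac d2+\frac{\sqrt{6n+2}-1}{2}<\frac d2+\sqrt{\frac{3n}2}.
\]
For the second pair,
\[
\kappa+\frac{3n}q=d-\frac{10d-3n}{116}\leq d-\frac{d}{29}<\frac{29d}{30}.
\]
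So \eqref{e.E} holds for all $\gamma$ in a neighborhood of $\gamma_n$.

\emph{The weights.} As in \cite[Lemma 5.1]{riv}, summation by parts gives
\[
K^s_{L,t}=L^{-s}E_{L,t}+s\int_{\lambda_1}^L\lambda^{-s-1}E_{\lambda,t}\,d\lambda\qquad(L\geq\lambda_1).
\]
Choose $\gamma\leq\gamma_n$ for which \eqref{e.E} holds and $\gamma+l\neq ms$. If $\gamma+l>ms$, both $K^s_{L,t}$ and $A_t^{-s}(\cdot,\cdot)$ are $O(L^{-s+(\gamma+l)/m})$ in $C^l(\Omega_\eps)$. If $\gamma+l<ms$, the right hand side converges in $C^l(\Omega_\eps)$ at the rate $L^{-s+(\gamma+l)/m}$. Its limit is $A_t^{-s}(\cdot,\cdot)$, because this is the limit of $K^s_{L,t}$ in the sense of distributions.
\end{proof}

\section{Caustics and Gaussian beams}\label{s.sharp}

We now prove Theorem \ref{t.sharp}. The obstruction for the spectral function is a caustic that survives perturbation. The obstruction for eigenfunctions is a Gaussian beam.

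\subsection{Stable caustics}

A critical point of corank $h$ has codimension $h(h+1)/2$, and it increases an oscillatory integral by a factor $\omega^{h/6}$. This count is familiar from Arnold's theory of caustics \cite{agv88}. We carry it out for the wave kernel.

\begin{proof}[Proof of the first point of Theorem \ref{t.sharp}]
Since $h+h(h+1)/2\leq d$, we can choose distinct indices $c(a,b)\in\{h+1,\dots,d\}$ for $1\leq a\leq b\leq h$. Let $p_0>0$ be a smooth $1$-homogeneous function on $\R^n\setminus\{0\}$ such that, for $\theta=(\theta_1,\dots,\theta_d)$ near $0$,
\[
p_0(\theta,1)=1+\sum_{a\leq b\leq h}\theta_a\theta_b\theta_{c(a,b)}+\sum_{c>h}\theta_c^2.
\]
In the Hessian of this function, consider the Schur complement of the block of indices larger than $h$. It is a symmetric $h\times h$ matrix with entries $(1+\delta_{ab})\theta_{c(a,b)}+O(|\theta|^2)$. As a function of $\theta$, it vanishes at $0$ and is a submersion there. Every function close enough to $p_0(\cdot,1)$ in $C^\infty$ therefore has, near $0$, a point where its Hessian has corank $h$.

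Take a chart centered at a point $0\in\man$ in which $d\mu_\man$ is the Lebesgue measure, and a positive symbol on $\man$ equal to $p_0(\xi)$ near $0$. Fix a small time $\tau>0$. At time $\tau$, the Hamiltonian flow maps $T_0^*\man\setminus\{0\}$ to $\{(\tau\nabla p_0(\xi),\xi)\}$. If $p=\sigma_A^{1/m}$ is $C^\infty$-close to this symbol, where $\sigma_A$ is the principal symbol of $A$, the image is $\{(\nabla S(\xi),\xi)\}$ with $S$ a $1$-homogeneous function close to $\tau p_0$. So there is $\xi_*=(\theta_*,1)$ such that the Hessian of $S(\cdot,1)$ at $\theta_*$ has a kernel $\mathcal N$ of dimension $h$. The point $x_*=\nabla S(\xi_*)$ is close to $(0,\dots,0,\tau)$. Hence $(x_*,0)\in\Omega_\eps$ for an $\eps>0$ independent of $p$.

The distribution $u=e^{-i\tau P}\delta_0$ is an elliptic Lagrangian distribution of the same order as $\delta_0$. After a cut-off to the chart, its Fourier transform is $e^{-iS(\xi)}a(\xi)$ for large $\xi$, where $a$ is a classical elliptic symbol of order zero \cite[Proposition 25.1.3]{ho85}.

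Let $\mathcal B$ be the set of points $\xi=\rho\xi_*+(\zeta+\zeta',0)$ such that
\[
\omega\leq\rho\leq2\omega,\qquad\zeta\in\mathcal N,\quad|\zeta|\leq c\,\omega^{2/3},\qquad\zeta'\in\mathcal N^\perp,\quad|\zeta'|\leq c\,\omega^{1/2}.
\]
By homogeneity and Taylor's formula, $|S(\xi)-\langle x_*,\xi\rangle|\leq1/10$ on $\mathcal B$ if $c$ is small. Moreover $a$ tends to a non-zero constant on $\mathcal B$ as $\omega\to+\infty$. The set $\mathcal B$ is the image of a fixed set under a linear map. Transport a fixed non-negative bump function by this map, multiply it by $e^{-i\langle x_*,\xi\rangle}$, and let $v$ be the inverse Fourier transform of the result. For large $\omega$,
\[
\|v\|_{L^1}=O(1),\qquad\|v\|_{H^N}=O(\omega^{N+n}),\qquad|\langle u,v\rangle|\geq c'\operatorname{Vol}(\mathcal B)=c''\omega^{1+\frac d2+\frac h6}.
\]
Outside any neighborhood of $x_*$, all Schwartz seminorms of $v$ are $O(\omega^{-N})$ for every $N$. We may thus cut $v$ off, keeping these three estimates, so that $\operatorname{supp}v\times\{0\}\subset\Omega_\eps$.

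Suppose that $\sup_{\Omega_\eps}|E_L|=O(L^{\gamma/m})$, where we may assume $\gamma\geq0$. Then
\[
G(\sigma)=\int E_{\sigma^m}(x,0)\,\overline{v(x)}\,dx=O\big((1+\sigma)^\gamma\big),\qquad
\langle u,v\rangle=\int_0^{+\infty}e^{-i\tau\sigma}dG(\sigma).
\]
Let $\delta>0$. By the Sobolev bounds on $v$, the range $\sigma>\omega^{1+\delta}$ contributes $O(1)$ to the last integral. By integration by parts, the remaining range contributes $O(\omega^{(1+\delta)(\gamma+1)})$. Comparing with the lower bound and letting $\delta\to0$ gives $\gamma\geq\frac d2+\frac h6$.
\end{proof}

\subsection{Gaussian beams}

\begin{proof}[Proof of the second point of Theorem \ref{t.sharp}]
On $S^n\subset\R^{n+1}$, let $u_N$ be the $L^2$-normalized multiple of $(x_1+ix_2)^N$. Complete the $u_N$ into an orthonormal eigenbasis of $\Delta+1$. Add a smoothing operator, diagonal in this basis, to obtain an operator $A$ with simple spectrum.

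Let $Q=1+i(x_1\partial_2-x_2\partial_1)(\Delta+1)^{-1/2}$. Then $\langle Qu_N,u_N\rangle=O(1/N)$. On the unit cosphere bundle, the principal symbol of $Q$ is
\[
1-(x_1\xi_2-x_2\xi_1)=\frac12\Big((x_1-\xi_2)^2+(x_2+\xi_1)^2+\sum_{a\geq3}(x_a^2+\xi_a^2)\Big).
\]
It is comparable to the squared distance to a closed orbit $\Gamma$ of the geodesic flow.

For small $t$, the image of $\Gamma$ under the canonical transformation of $W_t$ projects to an embedded curve in $S^n$. Let $f$ be a smooth function comparable to the squared distance to this curve. By Egorov's theorem, the principal symbol of $W_t^{-1}fW_t$ is at most a constant times that of $Q$. The sharp G\aa rding inequality gives
\[
\int f\,|W_tu_N|^2\leq C\langle Qu_N,u_N\rangle+C\|u_N\|_{H^{-1/2}}^2=O(1/N).
\]
Half of the mass of $W_tu_N$ therefore lies in a tube of radius $O(N^{-1/2})$ and volume $O(N^{-d/2})$. Hence $\|W_tu_N\|_{L^\infty}\geq cN^{d/4}$.
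\end{proof}

\appendix

\section{Proof of Lemma \ref{l.waves}}\label{s.appendix}

We use the calculus of Fourier integral operators associated with canonical graphs \cite[\S25.3]{ho85} and the construction of geometric optics, as in \cite{ho68}. We first build one quadruple for each covector $\xi_0\in T^*_{x_0}\man$ with $p(x_0,\xi_0)=1$.

\subsection{The phase}

Choose coordinates $x=(x',x_n)$ centered at $x_0$ in which $\xi_0=(0,\dots,0,1)$. Euler's identity gives $\partial_{\xi_n}p(0,\xi_0)=1$. The Cauchy problem
\[
p(x,\partial_x\phi_0(x,\eta))=\eta_n,\qquad\phi_0(x',0,\eta)=\langle x',\eta'\rangle,\qquad\partial_x\phi_0(0,\xi_0)=\xi_0
\]
is thus non-characteristic. It has a solution, $1$-homogeneous in $\eta$, for $x$ near $0$ and $\eta$ in a cone around $(0,\dots,0,1)$. The map $\eta\mapsto\partial_x\phi_0(0,\eta)$ is the inverse of the homogeneous local diffeomorphism $\xi\mapsto(\xi',p(0,\xi))$. So $\phi_0$ generates a local canonical transformation
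\[
\mathcal C:(\partial_\eta\phi_0,\eta)\mapsto(x,\partial_x\phi_0),\qquad\text{with }p\circ\mathcal C=\eta_n.
\]

For small $t$, and on a slightly smaller domain, solve
\[
\partial_\tau\phi=\sum_\ell t_\ell\,b_\ell(x,\partial_x\phi),\qquad\phi|_{\tau=0}=\phi_0,\qquad0\leq\tau\leq1.
\]
We keep $x$ in $B(x_0,\eps')$, so only the parameters $t'$ occur. Let $\Phi(t',x,\theta)$ be the value of $\phi$ at $\tau=1$ and $\eta=(\theta,1)$. Differentiating the equation at $t=0$ gives
\[
\partial_{t_\ell}\Phi(0,0,\theta)=b_\ell\big(0,\partial_x\phi_0(0,(\theta,1))\big).
\]
The function $\eta_n(\eta'/\eta_n)^\alpha$, read in the variable $\xi=\partial_x\phi_0(0,\eta)$, is $1$-homogeneous. By Definition \ref{d.ample}, some linear combination of the $b_\ell(0,\cdot)$ has the same $r$-jet at $\xi_0$. In other words, there is a vector $w_\alpha$ with
\[
w_\alpha\cdot\partial_{t'}\Phi(0,0,\theta)=\theta^\alpha+O(|\theta|^{r+1}).
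\]
By continuity, the second point of the lemma holds once $c$ and $t_0$ are small and $x$ lies in a small open neighborhood $V\subset B(x_0,\eps')$ of $x_0$.

\subsection{The amplitude and the operators $S_\rho$}

Let $a_0(x,\eta)$ be a symbol of order zero, with $x$-support in a compact subset of $V$ and $\eta$-support in $\{|\eta'|\leq c\eta_n,\ \eta_n\geq1\}$. Take it equal to $1$, for large $\eta$, in a conic neighborhood of $(0,\xi_0)$. The operator
\[
Fu(x)=\int e^{i\phi_0(x,\eta)}a_0(x,\eta)\,\hat u(\eta)\,d\eta
\]
is a Fourier integral operator of order zero associated with $\mathcal C$, elliptic at the point under consideration. Hence $(x_0,\xi_0)$ has a conic neighborhood $\Gamma$ with the following property. Every pseudo-differential operator $Q$ of order zero microsupported in $\Gamma$ equals $FG$ modulo a smoothing operator. Here $G$ is a Fourier integral operator of order zero from $\man$ to $\R^n$, associated with $\mathcal C^{-1}$, with compactly supported kernel.

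Geometric optics solves the equation $\partial_\tau u=i\sum_\ell t_\ell B_\ell u$ with initial value $FGv$. After decreasing $t_0$, it gives
\begin{equation}\label{e.optics}
W_tQv(x)=\int e^{i\phi|_{\tau=1}}\,a(t',x,\eta)\,\widehat{Gv}(\eta)\,d\eta+R_tv(x),
\end{equation}
where $a$ is a symbol of order zero depending smoothly on $t'$, and $R_t$ is smoothing, uniformly in $t$. Since $\eta$ is only a parameter in the transport equations, the $\eta$-support of $a$ stays in $\{|\eta'|\leq c\eta_n,\ \eta_n\geq1\}$. Its $x$-support stays in $V$. The operators $B_\ell$ with $\ell\notin I(x_0)$ annihilate functions supported in $V$, which is why $a$ depends only on $t'$.

Substitute $\eta=\rho(\theta,1)$, so that $d\eta=\rho^dd\theta\,d\rho$, and set
\[
a_\rho(t',x,\theta)=a(t',x,\rho\theta,\rho),\qquad S_\rho v(\theta)=\rho^{d/2}\,\widehat{Gv}(\rho\theta,\rho).
\]
The first point of the lemma is then clear, and the integral in \eqref{e.optics} equals $\int_1^{+\infty}\langle S_\rho v,g_\rho(t',x)\rangle\,d\rho$.

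We turn to the third point. Let $D_n=-i\partial_n$ on $\R^n$, and define $G_0=G$ and $G_{b+1}=D_nG_b-G_bP$. Since $p\circ\mathcal C=\eta_n$, the principal symbol of order one cancels at each step. Each $G_b$ is therefore a Fourier integral operator of order zero associated with $\mathcal C^{-1}$, and is bounded on $L^2$. By induction,
\[
(D_n-\omega)^NG=\sum_{b=0}^N\binom Nb G_b\,(P-\omega)^{N-b}.
\]
Thus $\|(D_n-\omega)^NGv\|_{L^2}\leq C_N\|v\|_{L^2}$ for $v\in\calH_\omega$. If $u$ is supported in a fixed compact set, Plancherel's formula and the Cauchy--Schwarz inequality give $\|\hat u(\cdot,\rho)\|_{L^2(\R^d)}\leq C\|u\|_{L^2}$ for every $\rho$. Taking $u=(D_n-\omega)^NGv$, we obtain
\[
|\rho-\omega|^N\,\|S_\rho v\|\leq C_N\|v\|_{L^2}\qquad\text{for all }N\geq0.
\]
This is the third point.

\subsection{Conclusion}

Cover $T^*_{x_0}\man\setminus\{0\}$ by finitely many of the cones $\Gamma$. Write $\mathrm{Id}=Q_0+\sum Q$, with one operator $Q$ microsupported in each cone and with $Q_0$ microsupported away from the fiber over $x_0$. If $U$ and $t_0$ are small enough, propagation of singularities shows that the kernel of $W_tQ_0$ is smooth on $U\times\man$, uniformly for $|t|\leq t_0$. A smoothing operator maps $v\in\calH_\omega$ to a function of size $O(\omega^{-N}\|v\|_{L^2})$. Summing \eqref{e.optics} over the cones therefore gives \eqref{e.waves}. \qed

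\end{document}
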